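\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\title{How free is the homology of long knots}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem*{mainthm}{Theorem \ref{main}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand\R{{\mathbb R}}
\newcommand\Z{{\mathbb Z}}
\newcommand\Q{{\mathbb Q}}
\newcommand\F{{\mathbb F}}
\newcommand\Si{\Sigma^\infty}
\newcommand\Oi{\Omega^\infty}
\newcommand\gr{\operatorname{gr}}
\newcommand\Tot{\operatorname{Tot}}
\newcommand\Ind{\operatorname{Ind}}
\newcommand\sk{\operatorname{sk}}
\newcommand\nbox{\quad$\Box$\medskip}
\newcommand\pf{\noindent{\bf Proof: }}

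\begin{document}
\maketitle\sloppy

\begin{abstract}
The homology of the space of long knots in $\R^d$, $d\geq4$, is shown to be a free graded commutative algebra over every field. Modulo $p$ it is also free with respect to the Dyer--Lashof--Cohen operations. As a Hopf algebra it is therefore the homology of a product of single and double loop spaces of spheres. No degeneration of Vassiliev's spectral sequence is assumed.
\end{abstract}

\section{Introduction}

\subsection{Freeness for diagrams. Freeness for classical knots}

Let $Emb_d$ be the space of long knots in $\R^d$. Concatenation makes its homology over a field a commutative and cocommutative Hopf algebra. We call such an algebra {\it free} if it is polynomial on even generators and exterior on odd ones. In characteristic $2$ we require all generators to be polynomial. Over $\Q$ freeness is automatic for $d\geq4$. In positive characteristic it is a strong condition, which fails for many H-spaces, for example for $\mathbb{CP}^\infty$.

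Two freeness theorems are known for knots. V.~Tourtchine \cite[Section~11]{T1} proved that the first term of Vassiliev's spectral sequence is free over every field. In particular, so is the bialgebra of chord diagrams. For $d=3$, R.~Budney \cite{Bu} proved that the space of long knots is a free algebra over the little $2$-cubes. R.~Budney and F.~Cohen \cite{BC} deduced a description of its homology in terms of homology operations applied to the homology of prime knots. D.~Sinha proposed to look for analogues of Budney's theorem in higher dimensions \cite[Introduction]{Si}.

Neither argument reaches the homology of $Emb_d$ for $d\geq4$. Budney's rests on the topology of $3$-manifolds. Tourtchine's would suffice for the product if the spectral sequence degenerated. It does so over $\Q$ \cite{LTV}. Modulo $p$, the closely related spectral sequence of Sinha degenerates in a range depending on $p$ \cite{BH}, but for $d=3$, $p=2$ it has a non-zero higher differential \cite{MS}. A single differential hitting a $p$-th power could destroy freeness.

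\subsection{Higher dimensions. Homology operations}

For $d\geq4$ the space $Emb_d$ is a double loop space \cite{Sa}. Its mod $p$ homology therefore carries the Browder bracket and the operations \cite[Part~III]{CLM}
$$
\xi\colon H_j\to H_{p(j+1)-1},\qquad \zeta\colon H_j\to H_{p(j+1)-2}.
$$
For odd $p$ they are defined when $j$ is odd, and $\zeta x=\beta\xi x-\operatorname{ad}^{p-1}(x)(\beta x)$, where $\beta$ is the Bockstein. For $p=2$ there is only $\xi$, and it is defined for all $j$.

\begin{mainthm}
Let $d\geq4$ and let $p$ be any prime. There are primitive classes $x_i$ such that $H_*(Emb_d;\F_p)$ is the free algebra on the following generators:
\begin{center}
\begin{tabular}{|l|l|l|}
\hline
case & generators given by $x_i$ & model $M_i$\\
\hline
$p=2$ & $\xi^kx_i$, \ $k\geq0$ & $\Omega^2S^{|x_i|+2}$\\
$p$ odd, $|x_i|$ odd & $\xi^kx_i$, \ $\zeta\xi^kx_i$, \ $k\geq0$ & $\Omega^2S^{|x_i|+2}$\\
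$p$ odd, $|x_i|$ even & $x_i$ & $\Omega S^{|x_i|+1}$\\
\hline
\end{tabular}
\end{center}
In particular, $H_*(Emb_d;\F_p)\simeq\bigotimes_iH_*(M_i;\F_p)$ as Hopf algebras. The same holds for the space $Emb_d^+$ of long knots modulo immersions.
\end{mainthm}

In \cite{T1}, dropping the one-term relation was shown to add one tensor factor $H_*(\Omega^2S^{d-1})$. By Theorem~\ref{main}, the whole homology is made of factors of this kind.

\subsection{Main results}

Besides Theorem~\ref{main} we prove two versions of the Milnor--Moore theorem. By Theorem~\ref{env}, the mod $p$ homology of the classifying space $BEmb_d$, after passing to the associated graded for the complexity filtration, is the enveloping algebra of a canonical Lie algebra. The classes $x_i$ correspond to a basis of this Lie algebra. By Theorem~\ref{integral}, the ring $H_*(Emb_d;\Z)/\text{torsion}$ is freely generated by primitive classes. Corollary~\ref{torsion} gives $p$-torsion in infinitely many degrees for every $p$. We do not determine the number of classes $x_i$ in each degree, and we do not decide whether the spectral sequence degenerates.

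The proof uses the sector in which the spectral sequence is concentrated \cite[Section~9]{T1}. Complexity $n$ contributes only to the degrees from $n(d-3)$ to $n(d-2)-1$. For $d\geq4$ the ratio of these bounds is less than $2$. As a result, every cohomology class comes stably from a complex in the Freudenthal range. We use this to extract $p$-th roots of primitive homology classes.

Orthogonal calculus was applied to the homology of embedding spaces in \cite{ALV}. Our root plays the part of the dual of a divided power, and the link between divided powers and enveloping algebras goes back to \cite{An}, see also \cite{Ha,T1}. The role of Steenrod operations as obstructions in the tower of $\Si\Oi$ is studied in \cite{KM}.

\section{The space $Emb_d^+$ and its deloopings}\label{models}

Let $V$ run over the finite-dimensional Euclidean spaces and their isometric embeddings. Throughout the paper
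$$
\R^d=\R^4\oplus V,\qquad d=4+\dim V,
$$
and ``natural'' means continuously natural in $V$.

The space $Emb_d^+$ is the homotopy fiber of the inclusion of long knots into long immersions. We use the following results.

\smallskip
(K1) \cite{Si}. The space $Emb_d^+$ is equivalent to the homotopy totalization $X=\Tot K^\bullet$, where $K$ is the Kontsevich operad of $\R^d$. The space $K^k$ is equivalent to the space of $k$ distinct ordered points in $\R^d$. The McClure--Smith construction makes $X$ a double loop space. The homology spectral sequence of $K^\bullet$ converges by \cite[Theorem~3.2]{Bo}, so that $\Si X\to\Tot\Si K^\bullet$ is an equivalence.

\smallskip
(K2) \cite[Theorems~1 and~3]{Sa}. The operad inclusion $K^k\subset(S^{d-1})^{\binom k2}$ induces a double loop map $X\to\Omega^2S^{d-1}$ with homotopy fiber $Emb_d$. This fiber sequence deloops twice to a fibration with a section.

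\smallskip
We take the axis of the long knots in $\R^4$. Then $X$, the map $X\to\Omega^2S^{d-1}$ and their deloopings are natural, since they are obtained functorially from natural operads with multiplication.

\section{Narrow functors}

For a functor $E$ from Euclidean spaces to spectra, let $E\to T_nE$ be Weiss's universal approximation by a functor which is polynomial of degree $\leq n$. The operation $T_n$ preserves cofiber sequences. A spectrum is called {\it $m$-connective} if its homotopy vanishes in degrees below $m$. We need two standard facts, cf.~\cite{W}, \cite[Section~11]{BO}, \cite{ALV}.

\smallskip
(W1) Spectrum-valued polynomial functors of degree $\leq n$ are closed under shifts, extensions and homotopy colimits. They include the functors $\Si S^{jV}$, $j\leq n$.

\smallskip
(W2) If $E(V)$ is $((n+1)\dim V-c)$-connective for a constant $c$, then $T_nE\simeq *$.

\smallskip
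Let $\mathcal S_n$ be the class of functors obtained from $\Si S^{nV}$ by finitely many shifts and extensions. Clearly $\mathcal S_i\wedge\mathcal S_j\subset\mathcal S_{i+j}$.

\begin{definition}
A functor $E$ has {\it type $(a,b)$} if there is a sequence $E=R_1\leftarrow R_2\leftarrow\cdots$ such that, for all $n$ and $V$:

1) $R_n(V)$ is $(n(d-3)+a)$-connective;

2) the cofiber $R_n/R_{n+1}$ lies in $\mathcal S_n$, and its value at $V$ is a finite spectrum of dimension $\leq n(d-2)+b$.
\end{definition}

By (W1) and (W2) one then has $E/R_{n+1}=T_nE$. So the type is a property of the Weiss tower, and it is preserved by extensions. The {\it complexity filtration} of homology is
$$
F^nH_*(E)=\ker\bigl(H_*(E)\to H_*(T_{n-1}E)\bigr).
$$
It is finite in each degree and is preserved by natural maps.

\begin{lemma}\label{smash}
If $E$ and $E'$ have types $(a,b)$ and $(a',b')$, then $E\wedge E'$ has type $(a+a',b+b')$. Over a field, its complexity filtration is the tensor product filtration.
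\end{lemma}

\pf Take $\operatorname{hocolim}_{i+j\geq n}R_i\wedge R'_j$ as the $n$-th term. It has the required connectivity, and the successive cofibers are
$$
\bigvee_{i+j=n}(R_i/R_{i+1})\wedge(R'_j/R'_{j+1}).
$$
The second assertion is the K\"unneth formula for filtered complexes over a field. \nbox

\begin{definition}
A functor $W$ with values in connected pointed spaces is {\it narrow of index} $\epsilon\in\{0,1\}$ if $\Si W$ has type $(\epsilon,\epsilon-1)$.
\end{definition}

By Lemma~\ref{smash}, the smash powers of a narrow functor are narrow of the same index.

\section{Knot spaces are narrow}

\begin{proposition}\label{narrow}
The functors $X$ and $\Omega^2S^{d-1}$ are narrow of index $0$. Their classifying spaces are narrow of index $1$.
\end{proposition}

\pf By \cite{ALV}, the functor $\Si K^k$ is polynomial. Its $n$-th Weiss layer is a finite wedge of functors $\operatorname{Map}(\Pi,\Si S^{n\R^d})$, where $\Pi$ is a partition complex equivalent to a wedge of $n$-spheres. This layer lies in $\mathcal S_n$, and its homology is $H_{n(d-1)}(K^k)$.

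The fiber of $\Tot_k\Si K^\bullet\to\Tot_{k-1}\Si K^\bullet$ is $\Sigma^{-k}N^k$, where $N^k$ is the total fiber of the cube of codegeneracies. The homology of the $n$-th Weiss layer of $N^k$ is the normalized part of $H_{n(d-1)}(K^k)$. This is a free abelian group. It is dual to the group spanned by forests with $n$ edges on $k$ vertices, none of them isolated, modulo the Arnold relations \cite{T1,Si}. It vanishes unless
$$
n+1\leq k\leq2n.
$$
So the $n$-th layer of $\Sigma^{-k}N^k$ is a wedge of spheres of dimension
\begin{equation}\label{sector}
n(d-1)-k\in[\,n(d-3),\ n(d-2)-1\,].
\end{equation}

For $k>2n$ only layers of degree $>n$ occur. Hence the fiber of $\Si X\to\Tot_{2n}$ is $(n+1)(d-3)$-connective, and $T_n\Si X=T_n\Tot_{2n}$ by (W2). The functor $\Tot_{2n}$ is a finite extension of the layers just described. Now \eqref{sector} gives type $(0,-1)$.

For $\Omega^2S^{d-1}$ use the natural Snaith splitting. Its summands are $C_n(\R^2)_+\wedge_{\Sigma_n}S^{n(\R\oplus V)}$, and the configuration space $C_n(\R^2)$ is equivalent to a finite free $\Sigma_n$-complex of dimension $n-1$. This again gives type $(0,-1)$.

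Let $W$ be either of these two loop spaces. The bar filtration of $\Si BW$ has quotients $\Sigma^r\Si W^{\wedge r}$, $r\geq1$, of type $(r,0)$. So each finite stage has type $(1,0)$. The quotient by the $n$-th stage is $(n+1)(d-2)$-connective. It affects neither $T_n$ nor the required connectivity of $R_{n+1}$. \nbox

\begin{remark}\label{sinha}
The associated graded of the complexity filtration of $H_*(X)$ is the limit term of Sinha's spectral sequence. Indeed, fix a degree $j$ and put $k=n(d-1)-j$. Both $T_{n-1}\Si X$ and $\Tot_{k-1}$ map to $T_{n-1}\Tot_{k-1}$. The first fiber has cells only in dimensions below $j$, and the second only above $j$. So both maps are injective on $H_j$, and $F^nH_j$ is the kernel of $H_j(X)\to H_j(\Tot_{k-1})$.
\end{remark}

\section{Homology of $QB$}\label{QB}

Until Section~\ref{Z}, coefficients are in $\F_p$. Let $B$ be a connected complex and $QB=\Oi\Si B$. We recall three facts.

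\smallskip
(Q1) \cite[Part~I]{CLM}. The algebra $H_*(QB)$ is free on the admissible iterated Dyer--Lashof operations $Q^Ix$ satisfying the excess condition, where $x$ runs over a basis of $\tilde H_*(B)$. An operation of length $\ell$ has {\it weight} $p^\ell$, and weights add under the product. If the reduced diagonal of $B$ is null-homotopic, the primitives are spanned by all the classes $Q^Ix$, with $p$-th powers counted as operations.

\smallskip
(Q2) \cite[Section~6]{K1}, \cite{K2}. The $k$-th Goodwillie approximation $G_k$ of $\Si\Oi$ has layers $E\mapsto(E^{\wedge j})_{h\Sigma_j}$, $1\leq j\leq k$. There is a natural equivalence of $E_\infty$ ring spectra
$$
\Si_+QB\simeq\bigvee_{j\geq0}\Si(B^{\wedge j})_{h\Sigma_j},
$$
under which $G_k$ is the projection to the summands $1\leq j\leq k$. So the kernel of $\tilde H_*(QB)\to H_*(G_k\Si B)$ is the part of weight $>k$.

\smallskip
(Q3) \cite[Part~II, Section~1]{CLM}. The pairing $\circ\colon QB\wedge QB'\to Q(B\wedge B')$ satisfies
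$$
(Q^su)\circ v=\sum_iQ^{s+i}(u\circ\mathcal P^i_*v),
$$
where $\mathcal P^i_*$ are the dual Steenrod operations. (The formula is stated there for $E_\infty$ ring spaces. Apply it to $Q$ of the commutative monoid $S^0\vee B\vee B'\vee(B\wedge B')$.)

\smallskip
Let $\mathcal M_\ell\subset\tilde H_*(QB)$ be the span of the results of applying $\ell$ operations $Q^s$ or $\beta Q^s$ to classes of positive degree.

\begin{lemma}\label{length}
One has $\mathcal M_\ell\circ\mathcal M_{\ell'}\subset\mathcal M_{\ell+\ell'}$. If $B$ is $(m-1)$-connected, then $\mathcal M_\ell$ vanishes in degrees below $p^\ell m$.
\end{lemma}

\pf By the Nishida relations, $\mathcal M_\ell$ is stable under $\beta$ and all $\mathcal P^i_*$. So (Q3) and the Leibniz rule for $\beta$ move the operations out of both factors, one at a time. For the second assertion, a non-zero operation multiplies the degree by at least $p$. \nbox

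\section{Roots of primitive classes}

Let $W$ be narrow of index $\epsilon$, and write $T_n=T_n\Si W$. Fix $V$. For $m\geq1$ put
$$
N(m)=\Bigl\lfloor\frac{m-\epsilon}{d-3}\Bigr\rfloor .
$$
Then $N(m')+N(m'')\leq N(m'+m'')$. The fiber of $\Si W\to T_{N(m)}$ is $(m+1)$-connective, so this map is an isomorphism on $H_m$ and $H^m$, with any coefficients. Since $d\geq4$, we have $d-2\leq2(d-3)$. Hence for $n\leq N(m)$,
\begin{equation}\label{range}
\dim T_n\leq n(d-2)+\epsilon-1\leq2m-1 .
\end{equation}

Choose a cell structure on $T_n$ of this dimension. The quotient $T_n/\sk_{m-1}$ has cells in dimensions from $m$ to $2m-1$. By the Freudenthal theorem it is the suspension spectrum of a complex $B_{n,m}$ with the same cells. The reduced diagonal of $B_{n,m}$ is null-homotopic for dimension reasons. By adjunction we get a map
$$
f_{n,m}\colon W\to QB_{n,m},\qquad n\leq N(m).
$$
It is defined for the chosen $V$ only. Its kernel on $H_m(W)$ is $F^{n+1}H_m(W)$.

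\begin{lemma}\label{weight}
If $y\in F^sH_*(W)$ and $s>kn$, then $(f_{n,m})_*y$ has no terms of weight $\leq k$.
\end{lemma}

\pf By (W1) and (Q2), the functor $G_kT_n$ is polynomial of degree $\leq kn$. So the natural map $\Si W\to\Si\Oi T_n\to G_kT_n$ factors through $T_{kn}$ and kills $y$. Now evaluate at $V$, compose with $G_kT_n\to G_k\Si B_{n,m}$, and apply (Q2). \nbox

In the rest of this section and in the next one, $m$ is even or $p=2$. For a map of spectra $h\colon T_{N(m)}\to E$, denote by $\hat h\colon W\to\Oi E$ the resulting map of spaces.

\begin{proposition}\label{root}
For every primitive $w\in H_{pm}(W)$ there is a unique class $\rho w\in H_m(W)$ such that
\begin{equation}\label{defroot}
\hat h_*w=(\hat h_*\rho w)^p
\end{equation}
for all $m$-connective spectra $E$ and all maps $h\colon T_{N(m)}\to E$. The operation $\rho$ is linear, takes primitive values, and commutes with natural maps between narrow functors of the same index. Moreover,
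\begin{equation}\label{rootfil}
\rho(F^{pn+1})\subset F^{n+1}.
\end{equation}
\end{proposition}

\pf Put $N=N(m)$, $B=B_{N,m}$, $f=f_{N,m}$. By (Q1) and \eqref{range}:
\begin{equation}\label{gap}
\begin{array}{l}
H_j(QB)\text{ has no non-zero primitives for }2m\leq j<pm,\\
\text{and its primitives for $j=pm$ are the powers $x^p$, $x\in H_m(B)$.}
\end{array}
\end{equation}
So $f_*w=x^p$ for a unique $x$, which depends linearly on $w$.

Let $c\colon\Si B\to\Sigma(\sk_{m-1}/\sk_{m-2})$ be the connecting map. Its target is a wedge of $m$-spheres, and its composition with $T_N\to\Si B$ is null. Thus $(c_*x)^p=0$, and $c_*x=0$ by (Q1). The kernel of $c_*$ in $H_m(B)$ is $H_m(T_N)=H_m(W)$. Hence $x=f_*\rho w$ for a unique class $\rho w$.

Any map $h$ as in the statement is null on $\sk_{m-1}$. So $\hat h$ is the composition of $f$ with an infinite loop map, and \eqref{defroot} follows.

A natural map $W\to W'$ induces a map of the spectra $T_N$, so it commutes with $\rho$ by \eqref{defroot}. Applying this to the reduced diagonal $W\to W\wedge W$, we see that $\rho w$ is primitive.

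It is enough to prove \eqref{rootfil} for $n\leq N$, because $F^{N+1}H_m=0$. The class $(f_{n,m})_*w=((f_{n,m})_*\rho w)^p$ has weight $p$. If $w\in F^{pn+1}$, it vanishes by Lemma~\ref{weight}. Then $(f_{n,m})_*\rho w=0$, that is, $\rho w\in F^{n+1}$. \nbox

\section{Roots of powers and of brackets}

When $W$ is a loop space, the maps $f_{n,m}$ need not respect the product. The next lemma shows that the error has higher complexity.

\begin{lemma}\label{error}
Let $k\geq2$, and let $y_i\in F^{s_i}H_*(W)$, $1\leq i\leq k$, be primitive classes of total degree $pm$. If $\sum s_i\geq pn$, then
$$
\rho(y_1\wedge\dots\wedge y_k)\in F^{n+1}H_m(W^{\wedge k}).
$$
\end{lemma}

\pf By Lemma~\ref{smash}, we must show that this root maps to zero in
$$
\bigotimes_iH_{m_i}(W)/F^{n_i+1}
$$
whenever $\sum m_i=m$, $m_i\geq1$ and $\sum n_i\leq n$. We may assume $1\leq n_i\leq N(m_i)$. Put $B_i=B_{n_i,m_i}$ and $f_i=f_{n_i,m_i}$. The tensor product above embeds into $H_m(B_1\wedge\dots\wedge B_k)$.

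The functor $T_{n_1}\wedge\dots\wedge T_{n_k}$ is polynomial of degree $\leq\sum n_i\leq N(m)$. So the natural map to it from $\Si W^{\wedge k}$ factors through $T_{N(m)}\Si W^{\wedge k}$. Therefore \eqref{defroot} applies to the composition
$$
W^{\wedge k}\xrightarrow{\ f_1\wedge\dots\wedge f_k\ }QB_1\wedge\dots\wedge QB_k\xrightarrow{\ \circ\ }Q(B_1\wedge\dots\wedge B_k).
$$
By (Q1) it is enough to prove that
\begin{equation}\label{circ}
f_{1*}y_1\circ\dots\circ f_{k*}y_k=0.
\end{equation}

Each $f_{i*}y_i$ is primitive, so it is a sum of classes $Q^Ix$. By Lemma~\ref{weight}, only lengths $\ell_i$ with $p^{\ell_i}n_i\geq s_i$ occur. Choose one such term in each factor. If $\sum\ell_i\leq1$, then, since $k\geq2$,
$$
\sum s_i\leq\sum p^{\ell_i}n_i<p\sum n_i\leq pn,
$$
contrary to the assumption. So $\sum\ell_i\geq2$. By Lemma~\ref{length}, the left side of \eqref{circ} lies in $\mathcal M_2$. Its degree is $pm<p^2m$, hence it is zero. \nbox

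\begin{proposition}\label{power}
Let $W$ be narrow and naturally a loop space.

{\rm(i)} If $y\in F^nH_m(W)$ is primitive, then $\rho(y^p)\equiv y\pmod{F^{n+1}}$.

{\rm(ii)} If $y\in F^i$ and $z\in F^j$ are primitive, $|y|+|z|=pm$ and $i+j=pn$, then their graded commutator satisfies $\rho[y,z]\in F^{n+1}$.
\end{proposition}

\pf The spectrum $\Si W^k$ splits naturally into the summands $\Si W^{\wedge S}$, where $S$ runs over the non-empty subsets of $\{1,\dots,k\}$. Let $\mu_S\colon\Si W^{\wedge S}\to\Si W$ be the components of the multiplication. They induce the product $\mu_*$ on reduced homology, and $\mu_S$ is the identity if $|S|=1$. In particular, $F^i\cdot F^j\subset F^{i+j}$ by Lemma~\ref{smash}.

Let $B=B_{N(m),m}$ and $f=f_{N(m),m}$. Let $g_S\colon W^{\wedge S}\to QB$ be adjoint to the composition of $\mu_S$ with $\Si W\to\Si B$. Since $\mu_S$ is natural, \eqref{defroot} applies to $g_S$.

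The composition $W^k\to W\to QB$ is the loop sum of the maps $g_S$, precomposed with the projections. For primitive classes $y_1,\dots,y_k$ this gives
\begin{equation}\label{partitions}
f_*(y_1\cdots y_k)=\sum_\pi\pm\prod_{S\in\pi}g_{S*}\Bigl(\bigwedge_{i\in S}y_i\Bigr),
\end{equation}
where $\pi$ runs over the partitions of $\{1,\dots,k\}$ and the signs are Koszul signs. Every factor on the right is primitive.

Take $k=p$ and all $y_i=y$. By \eqref{gap}, the factors with $1<|S|<p$ vanish. Two partitions remain, and \eqref{defroot} gives
$$
\rho(y^p)=y+\mu_*\rho(y^{\wedge p}).
$$
Now take $k=2$. Since $H_*(QB)$ is graded commutative, \eqref{partitions} gives
$$
\rho[y,z]=\mu_*\rho(y\wedge z)-(-1)^{|y||z|}\mu_*\rho(z\wedge y).
$$
Both assertions follow from Lemma~\ref{error}. \nbox

\section{Freeness with respect to the product}

Let $A$ be the mod $p$ homology of one of the spaces
$$
Emb_d^+,\qquad BEmb_d^+,\qquad Emb_d,\qquad BEmb_d,
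$$
and let $P$ be its restricted Lie algebra of primitives.

In the first two cases the filtration and the operation $\rho$ are provided by Propositions~\ref{narrow} and~\ref{root}. In the last two cases, (K2) shows that $A$ is a Hopf subalgebra of $H_*(X)$, respectively $H_*(BX)$. We give it the induced filtration. Its primitives are those killed by the natural map to $\Omega^2S^{d-1}$, respectively to $B\Omega^2S^{d-1}$. These targets are narrow, so $P$ is stable under $\rho$ in all four cases.

By \eqref{rootfil}, $\rho$ induces linear maps
$$
\bar\rho\colon\gr^{pn}P_{pm}\to\gr^nP_m\qquad(m\text{ even or }p=2).
$$
Set $\bar\rho=0$ in all other bidegrees, and put $L=\ker\bar\rho$.

\begin{theorem}\label{env}
Let $d\geq4$.

{\rm(i)} All $p$-th powers of positive degree vanish in the dual of $A$, and $A$ is primitively generated.

{\rm(ii)} Let $z_i\in P$ lift a bihomogeneous basis of $L$. Then the elements $z_i^{p^k}$ form a basis of $P$. Here $k\geq0$, except that $k=0$ if both $p$ and $|z_i|$ are odd.

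{\rm(iii)} $L$ is a Lie subalgebra of $\gr P$, and $\gr A$ is its universal enveloping algebra $U(L)$.
\end{theorem}

\pf (i) It is enough to treat the first two spaces. A class of degree $m$ is pulled back by a stable map from $B_{N(m),m}$, which has no cohomology in degree $pm$. Its $p$-th power is either a Steenrod operation applied to it or zero by parity, so it vanishes. By \cite[4.20 and Section~6]{MM}, $A$ is primitively generated and is the restricted enveloping algebra $u(P)$.

(ii) By Proposition~\ref{power}(i), $\bar\rho$ sends the $p$-th powers of any basis of $\gr^nP_m$ back to this basis. So these powers form a basis of a complement to $L$ in $\gr^{pn}P_{pm}$. By induction on the degree, the leading terms of the $z_i^{p^k}$ form a basis of $\gr P$.

(iii) By Proposition~\ref{power}(ii), $L$ contains all brackets. By Lemma~\ref{smash}, $\gr A$ is a Hopf algebra. The map $u(\gr P)\to\gr A$ is injective on primitives, hence injective. It is bijective because $A=u(P)$ has the same Poincar\'e series.

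Apply the restricted Poincar\'e--Birkhoff--Witt theorem to the basis from (ii), and expand exponents in base $p$. We find that the ordered monomials in the basis of $L$ form a basis of $\gr A$. (For odd $p$, odd elements have exponent at most $1$.) The same monomials span $U(L)$, so $U(L)\to\gr A$ is an isomorphism. \nbox

\begin{corollary}\label{free}
For $d\geq4$ and any field of coefficients, $H_*(Emb_d)$ and $H_*(Emb_d^+)$ are free algebras on primitive generators. So is the limit term of Sinha's spectral sequence for $Emb_d^+$.
\end{corollary}

\pf Over $\F_p$ these algebras are graded commutative, and the ordered monomials in the $z_i$ form a basis. For the limit term use Remark~\ref{sinha}. Over $\Q$ apply \cite{MM}. Any other field is obtained by extension of scalars. \nbox

\section{Freeness with respect to the operations}

\begin{theorem}\label{main}
Let $W$ be $Emb_d$ or $Emb_d^+$, $d\geq4$. Let $z_i\in H_*(BW)$ be as in Theorem~\ref{env}. There are primitive classes $x_i\in H_*(W)$ with homology suspensions $\sigma x_i=z_i$, and $H_*(W)$ is the free algebra on the generators listed in the table of Section~1. As a Hopf algebra it is isomorphic to $\bigotimes_iH_*(M_i)$.
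\end{theorem}

Put $A=H_*(W)$ and let $\Ind A$ be its space of indecomposables.

\begin{lemma}\label{bar}
The suspension $\sigma\colon\Ind A\to PH_*(BW)$ is onto. For $p=2$ it is bijective. For odd $p$, if classes $u_j$ represent a basis of the odd part of $\Ind A$, then the classes $\zeta u_j$ represent a basis of $\ker\sigma$.
\end{lemma}

\pf Consider the bar spectral sequence
$$
E_2=\operatorname{Ext}_A(\F_p,\F_p)\Longrightarrow H^*(BW).
$$
It is a spectral sequence of Hopf algebras, because $W$ is a double loop space \cite{Cl}. Let $U$ be its part of filtration $1$, which is dual to the suspension of $\Ind A$. The elements of $U$ are primitive.

For $p=2$, Corollary~\ref{free} gives $E_2=\Lambda(U)$. All its primitives have filtration $1$, so there are no differentials.

For odd $p$ it gives $E_2=\Lambda(U_{odd})\otimes S(U_{even})$, the parity being that of the total degree. The primitives are spanned by $U$ and by the $p^k$-th powers of $U_{even}$. So the first possible differential is
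$$
d_{p-1}\colon U_{odd}\to\{v^p: v\in U_{even}\}.
$$
Let $U'$ be its kernel, and let $U''\subset U_{even}$ consist of those $v$ for which $v^p$ is in its image. Then
$$
E_p=\Lambda(U')\otimes S(U_{even})/(v^p:v\in U'').
$$

We claim that $U''=U_{even}$. Otherwise, take $v\in U_{even}\setminus U''$ of least degree. In degrees below $p|v|$, all primitives of $E_p$ have filtration $1$. Among the later non-zero differentials, consider those with the least source degree, and take the shortest one. Its values in that degree are primitives of $E_p$ of filtration $>1$. So its source degree exceeds $|v|$, and $v$ survives to $E_\infty$. The element $v^p\neq0$ has filtration $p$, so it cannot be hit by $d_r$ for $r\geq p$. This gives a non-zero $p$-th power in $H^*(BW)$, contrary to Theorem~\ref{env}(i). The claim is proved. All primitives of $E_p$ now have filtration $1$, and $E_p=E_\infty$.

Thus for every $p$ the algebra $E_\infty$ is generated in filtration $1$. Dually, every primitive of $H_*(BW)$ has bar filtration $1$, which means that it lies in the image of $\sigma$. The kernel of $\sigma$ consists of the boundaries of filtration $1$ in the homology spectral sequence. For $p=2$ it is zero. For odd $p$, since $d_{p-1}$ above is onto, the kernel has the basis
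$$
d^{p-1}[u_j|\cdots|u_j]\qquad(p\text{ entries}).
$$

It remains to identify these elements. Kochman \cite{Ko} proved that, for an odd class $u$ of a double loop space, the symmetric Massey product $\langle u\rangle^p$ is defined and equals $\zeta u$ up to a non-zero scalar. Let $a_1,\dots,a_{p-1}$ be a defining system for it. In the bar complex, the chain
$$
\sum_{k\geq2}\ \sum_{i_1+\dots+i_k=p}\pm[a_{i_1}|\cdots|a_{i_k}]
$$
has leading term $\pm[a_1|\cdots|a_1]$ and boundary $\pm[\sum_ia_ia_{p-i}]$. Hence $d^{p-1}[u|\cdots|u]$ is a non-zero multiple of $[\zeta u]$. \nbox

\noindent{\bf Proof of Theorem~\ref{main}:} The classes $x_i$ exist by Lemma~\ref{bar}. They can be chosen primitive because $A$ is primitively generated. One has $\sigma\xi x=(\sigma x)^p$, see \cite[Part~III, Section~1]{CLM}. So by Theorem~\ref{env}(ii), the classes $x_i$ and $\xi^kx_i$ of the table are mapped by $\sigma$ to a basis of $PH_*(BW)$.

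For $p=2$ they are therefore a basis of $\Ind A$. For odd $p$ the kernel of $\sigma$ lies in even degrees, so those of odd degree are a basis of the odd part of $\Ind A$. Adding their images under $\zeta$, we obtain a basis of $\Ind A$ by Lemma~\ref{bar}.

The algebra $A$ is free by Corollary~\ref{free}, so any lift of a basis of $\Ind A$ generates it freely. Finally, $A$ and $\bigotimes_iH_*(M_i)$ are free on primitive generators of the same degrees \cite[Part~III]{CLM}. Hence they are isomorphic Hopf algebras. \nbox

\section{Integer coefficients}\label{Z}

\begin{corollary}\label{torsion}
For every $d\geq4$ and every prime $p$, the group $H_j(Emb_d;\Z)$ has a direct summand $\Z/p$ for infinitely many $j$.
\end{corollary}

\pf The rational homology of $Emb_d$ is non-zero in degrees $3d-9$ and $3d-8$ \cite{V}. So there is at least one class $x_i$, and for odd $p$ there is one of odd degree. Take such a class and put $u=\xi^kx_i$, $k\geq1$. The degree of $u$ is odd.

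Suppose that $\beta u=0$. Then $\beta\xi u$ equals $\zeta u$ for odd $p$, and $u^2$ for $p=2$ \cite[Part~III, Section~1]{CLM}. Both are non-zero by Theorem~\ref{main}. So for every $k$ the Bockstein is non-zero on $u$ or on $\xi u$. \nbox

\begin{theorem}\label{integral}
Let $d\geq4$, and let $A$ be the integral homology of $Emb_d$ or $Emb_d^+$ modulo torsion. Let $P$ be its group of primitives. Then
$$
A=S(P_{even})\otimes\Lambda(P_{odd}).
$$
\end{theorem}

\pf We first show that $A^*=\operatorname{Hom}(A,\Z)$ contains $a^k/k!$ for every element $a$ of even degree $m>0$. Since $Emb_d$ is a retract of $X$, it is enough to treat $X$.

Put $B=B_{N(m),m}$. The class $a$ comes from $H^m(\Si B;\Z)$, so it is the pullback of a primitive class $b\in H^m(QB;\Z)$. In the splitting (Q2), the rational homology of the $j$-th summand is spanned by $j$-fold products of primitive classes. So $b^k$ vanishes on it unless $j=k$. The integral homology of the $k$-th summand in degree $km$ is generated by products $y_1\cdots y_k$ with $y_i\in H_m(B;\Z)$, and
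$$
\langle b^k,y_1\cdots y_k\rangle=k!\prod_i\langle b,y_i\rangle .
$$
Thus all the values of $b^k$, and hence of $a^k$, are divisible by $k!$.

Now let $S=S(P_{even})\otimes\Lambda(P_{odd})$. By \cite{MM} the map $S\to A$ is a rational isomorphism, so $A^*\subset S^*$. The group $P$ is a direct summand of $A$, so $A^*\to P^*$ is onto. The ring $S^*$ is a free divided power algebra. Any of its elements of positive degree that vanishes on $P$ is an integral combination of products and divided powers of elements of lower degree. Induction on the degree gives $A^*=S^*$. \nbox

\end{document}
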